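# Star scale invariant random metrics and Lévy first passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lévy multiplicative chaos gives a meaning to the volume element $e^{X}dx$ when $X$ is an infinitely divisible field with logarithmic correlations. We give a meaning to the length element $e^{X}|dx|$. In every dimension $d\ge2$, under a subcriticality condition, the normalized Riemannian metrics of the cut-off fields converge in probability to a geodesic metric inducing the Euclidean topology. The limit solves the continuous star equation for distances, and it is the only solution in a natural class. We assume that the noise has exponential moments, and a Gaussian part or negative jumps. For Gaussian noise and $d\ge3$, this turns the tightness theorem of Ding, Gwynne and Zhuang into a convergence theorem on its whole range of parameters. The proofs are self-contained.

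## 1. Introduction

Mandelbrot [15] described intermittency by a fixed point equation: after a zoom, the object should look like itself times an independent random factor. Stationary models with a continuum of scales come from Kahane's multiplicative chaos [14] and from the log-infinitely divisible constructions of [2, 3]. The continuous star equation for random measures was formulated in [1] for lognormal factors, and by Rhodes, Sohier and Vargas [17] for infinitely divisible ones. Under moment and regularity assumptions, [17] identifies the solutions as Lévy multiplicative chaos, up to a random constant.

A random geometry needs distances as well as volumes. Write $e^h\cdot D$ for the metric obtained by weighting the lengths of a length metric $D$ by $e^h$. The star equation for distances is the following.

**$\star$-scale invariance.** *A stationary random length metric $D$ on $\mathbb R^d$ is $\star$-scale invariant if, for every $\epsilon\in\,]0,1]$,*
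$$D\overset{\rm law}=e^{\omega_\epsilon}\cdot D^\epsilon,\qquad \big(D^\epsilon(\epsilon x,\epsilon y)\big)_{x,y}\overset{\rm law}=\epsilon\,\big(D(x,y)\big)_{x,y},\tag{1}$$
*where $\omega_\epsilon$ is a stationary continuous process independent of $D^\epsilon$.*

For $d=1$, lengths are masses and (1) is the equation of [17]. For $d\ge2$ the equation is nonlinear, because a distance is an infimum over paths. No martingale is available, and even the exponent of the normalization is not explicit.

For Gaussian fields in the plane, this is the problem of the Liouville quantum gravity metric. Tightness was proved in [7, 10, 6], the subsequential limits were studied in [11], and Gwynne and Miller [12] proved uniqueness for the free field; see also [8]. For Gaussian fields in dimension $d\ge3$, Ding, Gwynne and Zhuang [9] proved tightness in the subcritical phase, and Contreras Hip and Zhuang [5] studied the subsequential limits. Uniqueness is left open in these two works. For noises with jumps, we know of no tightness result in any dimension $d\geq 2$.

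We prove convergence and uniqueness for Lévy noises in all dimensions (Theorems 4, 5 and 6). To our knowledge, this is new for $d\ge3$, and for noises with jumps when $d=2$. In the Gaussian planar case it gives a short proof of the analogue of [12] for white noise approximations.

Several ideas come from earlier work. The Efron–Stein inequality was applied to these metrics in [7, 6], and positivity of distances is obtained from a zero–one law in [9]. From [12, 13, 8] we take the comparison of two limits through their best bi-Lipschitz constants, the use of nested shells, and the idea of lowering the field to attract a geodesic. Counting local modifications in expectation goes back to van den Berg and Kesten [4].

Three further ideas make the proof short and free of planarity and Gaussian tools.

- We first prove compactness at record times of the diameter, and then show that records have bounded gaps.
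- We flatten the field on a small cube. There any two limits homogenize to multiples of the Euclidean distance, so we need not control the route of the geodesic.
- We estimate the resulting gain only in conditional expectation given the large scales. Martingale convergence makes the estimate almost sure.

Sections 2 and 3 state the results, Section 4 gives examples, and Section 5 lists what remains open. The proofs are in the appendices.

### 1.1. Notation

Throughout, $d\ge2$. Cubes are closed and parallel to the axes, $U_0=[0,1]^d$, and $\|\cdot\|_q$ is the $L^q(\mathbb P)$ norm. The constants $c,C>0$ may change from line to line.

A metric on $\mathbb R^d$ is *admissible* if it is geodesic, induces the Euclidean topology and has compact closed balls. We write $D(x,y;U)$ for the infimum of the $D$-lengths of paths from $x$ to $y$ within $U$. The *internal diameter* of $U$ is $\sup_{x,y\in U}D(x,y;U)$. We set
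$$\omega_D(j,U)=\sup\{D(x,y;U):x,y\in U,\ |x-y|\le e^{-j}\},$$
$$\kappa_D(\rho)=\inf\{D(x,y):x\in U_0,\ |x-y|\ge\rho\}.$$

## 2. Lévy first passage percolation

### 2.1. The generator

Let $\Lambda$, the *noise*, be an infinitely divisible independently scattered random measure [16] on $\mathbb R^d\times[0,\infty[$, with control measure $e^{dr}dz\,dr$ and Laplace exponent
$$\varphi(q)=bq+\tfrac12\sigma^2q^2+\int(e^{qu}-1-qu)\,\nu(du).$$
We call $r$ the *level*.

**Assumption 1.** *The function $\varphi$ is finite on $\mathbb R$, and either $\sigma>0$ or $\nu(]-\infty,0[)>0$.*

Let $f\ge0$ be smooth, radial, nonzero and supported in $B(0,1/2)$. Define
$$X_{s,t}(x)=\int_{\mathbb R^d\times[s,t[}f\big(e^r(x-z)\big)\,\Lambda(dz,dr),\qquad X_t=X_{0,t}.$$
With $\epsilon=e^{-t}$, this is the approximating family of [17] with a moving average generator and rate function $g(y)=y$. We have $\mathbb E[e^{qX_t(x)}]=e^{t\psi(q)}$, where $\psi(q)=\int\varphi(qf(z))\,dz$.

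Let $\mathcal F_s$ be generated by the noise at levels less than $s$. Let $\Lambda^s$ be the image of the noise at levels at least $s$ under $(z,r)\mapsto(e^sz,r-s)$. It has the law of $\Lambda$ and is independent of $\mathcal F_s$.

### 2.2. Limiting procedure

Let $D_{s,t}$ be the Riemannian distance with length element $e^{X_{s,t}(x)}|dx|$, and $D_t=D_{0,t}$. Then
$$D_t=e^{X_s}\cdot D_{s,t},\qquad D_{s,t}(x,y)=e^{-s}D_{t-s}(\Lambda^s)(e^sx,e^sy).\tag{2}$$
Put
$$a_t=\mathbb E[D_t(0,e_1)],\qquad \chi=\limsup_{t\to\infty}t^{-1}\ln a_t .$$

**Assumption 2.** *There is $q>d$ such that $\psi(q)+d<q(1+\chi)$.*

The maximum of $X_s$ on a bounded set grows at rate at most $\inf_{q>0}(\psi(q)+d)/q$. A cube of side $e^{-s}$ should have normalized diameter about $e^{X_s-(1+\chi)s}$. Assumption 2 thus asks that all small cubes have small diameter.

**Remark 3.** Define $\chi_0\le\chi$ in the same way with medians instead of means. If $\psi(q)+d<q(1+\chi_0)$ for some $q>0$, then automatically $q>d$, so Assumption 2 holds.

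Indeed, the length of the segment $[0,e_1]$ has mean $e^{t\psi(1)}$. For $q\ge1$ this gives $\chi_0\le\psi(1)\le\psi(q)/q$, hence $q>d$. For $q<1$, cut the segment into about $e^t$ pieces. By Lemma 12, its length has $q$th moment at most $Ce^{t(1-q+\psi(q))}$. Then $q(1+\chi_0)\le1+\psi(q)$, which is excluded.

### 2.3. Main property

**Theorem 4.** *Under Assumptions 1 and 2, $D_t/a_t$ converges in probability as $t\to\infty$, locally uniformly on $\mathbb R^d\times\mathbb R^d$, to an admissible random metric $D$. Moreover $a_{t+s}/a_t\to e^{\chi s}$ for every $s\ge0$.*

## 3. Star scale invariant random metrics

### 3.1. Construction

**Theorem 5.** *The metric $D$ of Theorem 4 satisfies, for every $s\ge0$, almost surely,*
$$D(\Lambda)=e^{X_s-\chi s}\cdot\Big(e^{-s}D(\Lambda^s)(e^s\,\cdot,e^s\,\cdot)\Big).\tag{3}$$
*In particular it solves (1), with $\epsilon=e^{-s}$ and $\omega_\epsilon=X_s-\chi s$.*

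By [17, Theorem 12], the measures $e^{\theta X_t-t\psi(\theta)}dx$ converge to a nontrivial $\star$-scale invariant measure when $\theta\psi'(\theta)-\psi(\theta)<d$. One noise therefore defines a scale invariant random metric measure space.

### 3.2. Uniqueness

Call a random length metric *local and isotropic* if it is a function of the noise and has two properties:

- its law is invariant under Euclidean isometries;
- the lengths of paths in an open set $U$ are determined by the noise over the $1/2$-neighbourhood of $U$.

**Theorem 6.** *Suppose Assumptions 1 and 2 hold. Let $\widetilde D$ be an admissible, local and isotropic metric satisfying (3) for $s=1$, with some exponent $\widetilde\chi$ in place of $\chi$. Suppose that the internal diameter of $U_0$ is in $L^p$ for some $p>d$ with $\psi(p)+d<p(1+\widetilde\chi)$. Then $\widetilde\chi=\chi$, and $\widetilde D$ is a deterministic multiple of $D$.*

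The metric $D$ itself satisfies these hypotheses. Subsequential limits are not known in advance to satisfy (3), so we work with a larger class.

**Definition 7.** A family of random length metrics is *regular* if:

- **(R1)** each of them is local and isotropic;
- **(R2)** there are $q>d$, $\beta>0$ and $C$ such that $\|\omega_D(j,U)\|_q\le CL^{d/q}e^{-\beta j}$ for all members $D$, all $j\in\mathbb N$ and all cubes $U$ of side $L\ge e^{-j}$;
- **(R3)** for each $\rho>0$, the variables $1/\kappa_D(\rho)$ form a tight family.

An admissible random metric $D$ is a *cascade metric* if there are numbers $\alpha_j>0$ and a regular family $(\widehat D_j)_{j\in\mathbb N}$ of admissible metrics such that, for every $j$, almost surely,
$$D=e^{X_j}\cdot\Big(\alpha_j\widehat D_j(\Lambda^j)(e^j\,\cdot,e^j\,\cdot)\Big).\tag{4}$$

The three theorems follow from two propositions.

**Proposition 8.** *Suppose $\varphi$ is finite and Assumption 2 holds. Then $(D_t/a_t)_{t\ge0}$ is regular. Every sequence $t_n\to\infty$ has a subsequence along which $D_t/a_t$ converges in probability, locally uniformly, to a cascade metric.*

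**Proposition 9.** *Under Assumption 1, any two cascade metrics are deterministic multiples of each other.*

## 4. Examples

### 4.1. Lognormal case

Take $\varphi(q)=\xi^2q^2/2$ and $\int f^2=1$. This is the field of [9], up to a change of the unit of length. There the exponent $Q$ is defined so that typical distances across an annulus are $e^{(\xi Q-1)t+o(t)}$, and tightness is proved for $Q>\sqrt{2d}$.

We have $1+\chi_0\ge\xi Q$ and $\inf_q(\psi(q)+d)/q=\xi\sqrt{2d}$. By Remark 3, Theorem 4 applies whenever $Q>\sqrt{2d}$.

### 4.2. An explicit condition

Let $m_\pm=\inf_{\lambda>0}(\psi(\pm\lambda)+d)/\lambda$. For every $\delta>0$, Lemma 12 and a union bound give $X_t\ge-(m_-+\delta)t$ on the unit ball with probability tending to one. Hence $\chi_0\ge-m_-$, and Assumption 2 holds as soon as
$$m_++m_-<1.$$
Replacing $\Lambda$ by $\gamma\Lambda$ multiplies $m_\pm$ by $\gamma$. So every noise satisfying Assumption 1 defines a metric for all small $\gamma>0$. This includes log-Poisson models, for which $\sigma=0$ and $\nu$ is a point mass on the negative axis.

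## 5. Conjectures and open problems

The second half of Assumption 1 is used only to lower the field in Lemma 22. For noises without it we prove Proposition 8, but not uniqueness.

**Conjecture 10.** *Theorem 4 remains true when $\sigma=0$ and all jumps are positive.*

We have not proved that Assumption 2 is necessary, and we say nothing about the boundary case.

**Conjecture 11.** *If $\inf_{q>0}(\psi(q)+d)/q>1+\chi$, then no normalization of $D_t$ converges to an admissible metric.*

Theorem 6 concerns solutions that are local functions of the noise. It would be interesting to classify the solutions of (1) in law, as [17] does for measures.

## Appendix A: Preliminary estimates

A *block* of level $j\in\mathbb N$ is a set $(z+e^{-j}[0,1[^d)\times[j,j+1[$ with $z\in e^{-j}\mathbb Z^d$. Its contribution to the field is supported in a set of diameter $Ce^{-j}$.

**Lemma 12.** *Let $\lambda>0$.*

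1. *If $Y$ is the contribution to $X_t$ of a block of level $j$, then $S=\sup|Y|+e^{-j}\sup|\nabla Y|$ satisfies $\mathbb E[e^{\lambda S}]\le C_\lambda$.*
2. *If $U$ is a cube of side $e^{-t}$, then*
$$\mathbb E\big[e^{\lambda\sup_U(\pm X_{s,t})}\big]\le C_\lambda e^{(t-s)\psi(\pm\lambda)},\qquad \mathbb E\big[e^{\lambda e^{-t}\sup_U|\nabla X_t|}\big]\le C_\lambda .$$

*Proof.* By scaling we take $j=0$ and $s=0$. Each derivative $\partial^\alpha Y(x)$ is the integral against $\Lambda$ of a bounded function over a set of bounded control measure. It therefore has bounded exponential moments of all orders. By the Sobolev embedding, $Y$ has a smooth version and $S\le C\sum_{|\alpha|\le d+1}\int|\partial^\alpha Y|$, the integrals being over a bounded set. Jensen's inequality gives (1).

For (2), write $X_t$ as the sum of the independent layers $Y_i=X_{i,(i+1)\wedge t}$. By (1), the variables $G_i=\sqrt d\,e^{-i}\sup_U|\nabla Y_i|$ have bounded exponential moments. For $x\in U$,
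$$\sup_U(\pm X_t)\le\sum_i\big(\pm Y_i(x)+e^{i-t}G_i\big),\qquad e^{-t}\sup_U|\nabla X_t|\le\sum_ie^{i-t}G_i.$$
Since $e^{\lambda\varepsilon G}\le1+\varepsilon e^{\lambda G}$ for $\varepsilon\le1$, the term $e^{i-t}G_i$ changes the $i$th factor of the expectation by a factor at most $1+Ce^{i-t}$. The product of these factors is bounded. ∎

**Lemma 13.** *Let $D$ be $D_t$, or one of the metrics $\widehat D_j$ of a cascade metric. Let $U$ be a cube of side $L\ge e^{-m}$, and let $F=D(x,y;U)$ with $x,y\in U$. For $q>2$ and $\varepsilon>0$,*
$$\mathbb E\big[(F-\mathbb E[F|\mathcal F_m])^2\big]\le C\|F\|_q\sum_{j\ge m}(Le^j)^\varepsilon\,\|\omega_D(j,U)\|_q .$$

*Proof.* Let $F_B$ be the value of $F$ after resampling the block $B$. By the Efron–Stein inequality, the left side is at most $\sum_B\mathbb E[(F_B-F)_+^2]$, summed over blocks of level at least $m$.

By (2) or (4), resampling replaces $D$ by $e^g\cdot D$. Here $g$ is supported near $B$, and $|g|\le S_B+S_B'$ with $S_B'$ an independent copy of $S_B$. Fix a minimizing path for $F$, and let $\ell_B$ be its length in the region influenced by $B$. Then $(F_B-F)_+\le e^{S_B+S_B'}\ell_B$.

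For blocks of level $j$, minimality gives $\ell_B\le C\omega_D(j,U)$, and bounded overlap gives $\sum_B\ell_B\le CF$. After integrating out $S'_B$, level $j$ contributes at most
$$C\,\mathbb E\Big[F\,\omega_D(j,U)\max_Be^{2S_B}\Big].$$
The maximum is over $C(Le^j)^d$ blocks. By Lemma 12, its $L^p$ norm is at most $C(Le^j)^\varepsilon$ for any fixed $p$. Hölder's inequality concludes. ∎

**Lemma 14.** *For a family satisfying (R1) and (R3), there are $c,C$ such that, for all members $D$ and all $r\ge2$,*
$$\mathbb P\big(D(B(0,1),\partial B(0,r))\le cr\big)\le Ce^{-cr}.$$

*Proof.* Call $z\in\mathbb Z^d$ *slow* if every path that starts in $z+U_0$ and moves by Euclidean distance $1$ has length at least $c_0$. These events have finite range of dependence. They fail with probability at most $p$, where $p$ is as small as we wish if $c_0$ is small.

A crossing path meets a self-avoiding chain of $\lfloor r/C\rfloor$ neighbouring unit cubes starting near the origin. There are at most $C^r$ such chains. In each chain, select $m\ge r/C'$ cubes that are far enough apart. The probability that half of them are not slow is at most $2^mp^{m/2}$.

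For small $p$, a union bound shows that, except with probability $Ce^{-cr}$, every chain has at least $m/2$ selected slow cubes. Each of them contributes $c_0$ to the length of the path, in disjoint regions. ∎

## Appendix B: Proof of Proposition 8

Fix $q$ as in Assumption 2, and $\chi'<\chi''<\chi$ with $\psi(q)+d<q(1+\chi')$. Set
$$\beta=\min\{1+\chi'-(\psi(q)+d)/q,\ 1-d/q\}>0.$$
Let $\Delta_t$ be the internal diameter of $U_0$ for $D_t$, and let $b_t=\|\Delta_t\|_q\ge a_t$. On bounded intervals, $b_t$ is bounded above and below.

For $u\in[0,1]$, the cube $U_0$ is a union of $3^d$ overlapping cubes of side $e^{-u}$. So (2) gives
$$b_{t+u}\le Cb_t,\qquad 0\le u\le1.\tag{5}$$
Call $t$ a *$\Gamma$-time* if $b_{t-j}\le\Gamma e^{-\chi'j}b_t$ for all integers $0\le j\le t$. Until Lemma 18, $\Gamma$ is fixed and $t$ ranges over $\Gamma$-times.

### B.1. Upper bounds

**Lemma 15.** *The metrics $D_t/b_t$ satisfy (R2), and the variables $(\Delta_t/b_t)^q$ are uniformly integrable.*

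*Proof.* Let $U$ have side $L\ge e^{-j}$. Choose $C(Le^j)^d$ subcubes of side $e^{-j}$ such that any subset of $U$ of diameter at most $e^{-j}/2$ lies in one of them.

Suppose $j\le t$. By (2), the internal diameter of a subcube $V$ is at most $e^{-j}\exp(\sup_VX_j)$ times an independent copy of $\Delta_{t-j}$. Bounding a maximum of $q$th powers by their sum, we get
$$\|\omega_{D_t}(j,U)\|_q\le CL^{d/q}e^{((\psi(q)+d)/q-1)j}\,b_{t-j}\le CL^{d/q}e^{-\beta j}b_t.\tag{6}$$
Suppose $j>t$. Straight segments give the bound $Ce^{-j}(Le^j)^{d/q}e^{t\psi(q)/q}$, which is at most $CL^{d/q}e^{-\beta j}e^{\chi't}$. Since $e^{\chi't}\le Cb_t$ at a $\Gamma$-time, (R2) follows.

For uniform integrability, fix a large $j$. Choose a finite set of points at distance at least $e^{-j}$ from $\partial U_0$ which is $Ce^{-j}$-dense in $U_0$. For each pair $z\ne z'$ of these points, translate the segment $[z,z']$ by $\pm e^{-j}/2$ in an orthogonal direction. Cover the two translates by chains of cubes of side $e^{-j'}$.

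If $j'-j$ is a large enough constant, both chains lie in $U_0$ and the $D_{j',t}$-metrics in them are independent. Let $A_\pm$ be the sums of the internal diameters along the chains. Then
$$\mathbb E[\min(A_+,A_-)^{2q}]\le\mathbb E[A_+^q]\,\mathbb E[A_-^q]\le C_jb_t^{2q}.$$
Multiply the minimum by the independent factor $\exp(\sup_{U_0}X_{j'})$ and sum over the pairs. For $t\ge j'$ we obtain
$$\Delta_t\le C\omega_{D_t}(j,U_0)+W_t,\qquad\|W_t\|_{2q}\le C_jb_t.$$
The first term has $L^q$ norm at most $Ce^{-\beta j}b_t$, and $j$ is arbitrary. For bounded $t$, all moments of $\Delta_t/b_t$ are bounded. ∎

### B.2. Compactness in probability

**Lemma 16.** *Every sequence of $\Gamma$-times tending to infinity has a subsequence along which, for each rational cube $U$, the function $D_t(\cdot,\cdot;U)/b_t$ converges almost surely, uniformly on $U\times U$, to a continuous pseudo-metric $d_U$.*

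*Proof.* Fix $x,y\in U$, and put $F_t=D_t(x,y;U)/b_t$. This is bounded in $L^q$, and $q>2$. By Lemmas 13 and 15,
$$\sup_t\|F_t-\mathbb E[F_t|\mathcal F_m]\|_2\to0\qquad\text{as }m\to\infty.$$
For fixed $m\le t$, we have $\mathbb E[F_t|\mathcal F_m]=\Phi_t(X_m|_U)$, where
$$\Phi_t(h)=\mathbb E[(e^h\cdot D_{m,t})(x,y;U)]/b_t.$$
These functions on $C(U)$ satisfy $\Phi_t(h)\le e^{\|h-h'\|_\infty}\Phi_t(h')$. As $\mathbb E[\Phi_t(X_m|_U)]$ is bounded, so is $\Phi_t(0)$. A subsequence therefore converges pointwise on the separable space $C(U)$. Along it, $\mathbb E[F_t|\mathcal F_m]$ converges almost surely and in $L^2$.

A diagonal argument in $m$ gives a subsequence of $F_t$ that converges in $L^2$. A second one treats all rational $U,x,y$. By (R2), the convergence is uniform in probability, hence almost sure along a further subsequence. ∎

### B.3. Nondegeneracy

**Lemma 17.** *The metrics $D_t/b_t$ satisfy (R3).*

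*Proof.* Bounded times are covered by Lemma 12. Suppose that (R3) fails for some $\rho_0$ along $\Gamma$-times $t_n\to\infty$. We may assume the convergence of Lemma 16.

Let $\rho<\rho_0$ be rational. A path that starts in $U_0$ and moves by $\rho_0$ begins with a piece that moves by $\rho$. This piece lies in one of finitely many rational cubes of side $4\rho$. So, for one such cube $V$, the random closed set
$$N=\{(x,y)\in V\times V:d_V(x,y)=0\}$$
contains a pair at distance $\rho$ with positive probability.

Within $V$, the metrics $D_{t_n}$ and $D_{j,t_n}$ differ by a factor at most $\exp(\sup_V|X_j|)$. Hence $N$ is a function of the noise at levels at least $j$, for every $j$. By Kolmogorov's zero–one law, $N$ is deterministic.

There is thus a deterministic pair at distance $\rho$ whose normalized distance within $V$ tends to $0$. By isotropy, for every pair $x,y$ at distance $\rho$,
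$$D_{t_n}\big(x,y;B(x,5\sqrt d\,\rho)\big)/b_{t_n}\to0\quad\text{in probability}.$$
As $d\ge2$, any two points are joined by finitely many steps of length exactly $\rho$, staying within $\rho$ of the segment between them. So $d_{U_0}$ vanishes on the points at distance more than $7\sqrt d\,\rho$ from $\partial U_0$.

Letting $\rho\to0$, we get $d_{U_0}=0$, that is, $\Delta_{t_n}/b_{t_n}\to0$. This contradicts $\|\Delta_t/b_t\|_q=1$ and the uniform integrability of Lemma 15. ∎

### B.4. From records to all times

**Lemma 18.** *There is $\Gamma$ such that every $t\ge0$ is a $\Gamma$-time.*

*Proof.* Put $g(t)=e^{-\chi't}b_t$. Call an integer $T$ a *record* if $g(T)\ge g(i)$ for all integers $0\le i\le T$. Records are $1$-times.

By (5) and $\chi''<\chi$, the sequence $e^{-\chi''n}b_n$ is unbounded. Its running maxima give infinitely many records $s$ with $b_s\ge b_0e^{\chi''s}$.

Fix $0<\delta<\chi''-\chi'$. Let $s$ and $T$ be records, and put $\rho=s^2e^{-s}$. The following two events have probability tending to one as $s\to\infty$, uniformly in $T$.

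- *The oscillation of $X_s$ on every ball of radius $\rho$ in $B(0,1)$ is at most $\delta s$.* To see this, let $s'=\lfloor s-2\ln s\rfloor$. Apply Lemma 12 to $\nabla X_{s'}$ and to $\pm X_{s',s}$, with $\lambda$ large, and take a union bound over $Ce^{ds}$ cubes.
- *Every path in $B(0,1)$ that moves by $\rho$ has $D_{s,s+T}$-length at least $c\rho b_T$.* This follows from (2), Lemmas 17 and 14, and the same union bound.

Take a path from $0$ to its first visit to $\partial B(0,1/2)$. Cut it each time it has moved by $\rho$, and replace the complete pieces by chords. On the two events, the $D_{s+T}$-length of each piece is at least $ce^{-\delta s}b_T$ times the $D_s$-length of its chord. Hence
$$\Delta_{s+T}\ge ce^{-\delta s}\,b_T\,D_s(0,\partial B(0,1/4)).$$
By Lemma 17, the last distance exceeds $cb_s$ with probability at least $3/4$. So $b_{s+T}\ge ce^{-\delta s}b_Tb_s$ for large $s$.

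Fix a large record $s$ with $b_s\ge b_0e^{\chi''s}$. Then $g(T+s)>g(T)$ for every record $T$, so consecutive records are at most $s$ apart.

Finally, let $T_-\le t<T_+$ be consecutive records, and let $t'\le t$. By (5),
$$g(t')\le Cg(\lfloor t'\rfloor)\le Cg(T_-)\le Cg(T_+)\le C^{s+2}g(t).\qquad∎$$

### B.5. The limits are cascade metrics

The family $(D_t/b_t)_{t\ge0}$ is now regular. By (R3), $a_t\ge cb_t$, so $(D_t/a_t)$ is regular too.

By Lemma 14 and (R2), distances within a given bounded set equal the internal distances of a large cube with high probability, uniformly in $t$. Lemma 16 thus gives a subsequence along which $D_t/a_t$ converges almost surely, locally uniformly, to a continuous function $D$.

By (R3) and Lemma 14, $D$ is a metric with the Euclidean topology and compact closed balls. Approximate midpoints pass to the limit, so $D$ is geodesic.

The regularity properties pass to the limit with the same constants.

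- For (R1), the quantities $D(x,y)\wedge D(x,U^c)$ are limits of local quantities, and they determine the lengths of paths in $U$.
- For (R2), the Arzelà–Ascoli theorem gives $D(x,y;U)\le\liminf D_t(x,y;U)/a_t$ for every cube $U$, and Fatou's lemma applies.
- For (R3), $\kappa_D(\rho)$ is the limit of the corresponding quantities.

By (5) and Lemma 18, $a_{t-j}/a_t$ is bounded above and below for each $j$. Extract further, so that for every $j$ the ratio $e^{-j}a_{t-j}/a_t$ converges to some $\alpha_j>0$ and $D_{t-j}/a_{t-j}$ converges to some $\widehat D_j$.

In (2), near-minimizing paths between close points stay in a small ball, uniformly along the subsequence. Therefore, locally uniformly as $y\to x$,
$$D(x,y)=e^{X_j(x)+o(1)}\,\alpha_j\widehat D_j(\Lambda^j)(e^jx,e^jy).$$
The two sides of (4) thus give the same length to every path. Both are length metrics, so they are equal. ∎

## Appendix C: Proof of Proposition 9

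Let $D$ and $\widetilde D$ be cascade metrics. A tilde marks the objects attached to $\widetilde D$, and we use the smaller of the two exponents $\beta$.

Set $R=20d$, $Q_r=[-r,r]^d$ and $Q_r(z,k)=z+e^{-k}Q_r$. A *site* is a pair $(z,k)$ with $z\in e^{-k}\mathbb Z^d$. Its *weight* is
$$w(z,k)=\alpha_ke^{X_k(z)},$$
which is $\mathcal F_k$-measurable.

For fixed $J$, the ratio $\alpha_{k+J}/\alpha_k$ is bounded above and below uniformly in $k$. Indeed, (4) expresses $\widehat D_k$ through $\widehat D_{k+J}$, this ratio and a copy of $X_J$. For both metrics, the distance from the origin to a given sphere is tight in $]0,\infty[$.

### C.1. Homogenization

**Lemma 19.** *There is a compact interval $I\subset\,]0,\infty[$ with the following property. Given $\delta,p>0$, for all large $L$ and every $j$ there is a number $\mu\in I$ such that, with probability at least $1-p$, the metric $d_L=L^{-1}\widehat D_j(L\,\cdot,L\,\cdot)$ satisfies*
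$$d_L(x,y;Q_R)\ge\mu|x-y|-\delta\quad\text{for all }x,y\in Q_R,$$
$$d_L(x,y;Q_2)\le\mu|x-y|+\delta\quad\text{for all }x,y\in Q_2.$$

*Proof.* All bounds below are uniform in $j$. Chains of unit cubes give $\|\widehat D_j(x,y;U)\|_q\le C(1+|x-y|)$ in any cube $U$ of side at least $1$.

By dyadic chaining, the internal diameter of a cube of side $\ell\ge1$ has $L^q$ norm at most
$$C\sum_{1\le2^i\le\ell}(\ell/2^i)^{d/q}2^i\le C\ell,$$
because $q>d$. Hence, for a fixed cube $U$ and small $\varepsilon\ge1/L$,
$$\Big\|\sup_{|x-y|\le\varepsilon}d_L(x,y;U)\Big\|_q\le C_U\,\varepsilon^{1-d/q}.\tag{7}$$

Fix a small $\ell>0$, and let $\mu\ell$ be a median of $d_L(0,\ell e_1)$. By the moment bound and Lemma 14, $\mu$ lies in a fixed compact interval $I$ once $L\ell$ is large.

With probability close to one, $d_L(0,\ell e_1)$ equals the internal distance in a large fixed cube. By Lemma 13 with $m=0$, this internal distance has variance $O(L^{-1+d/q+\varepsilon})$ for every $\varepsilon>0$. So $d_L(0,\ell e_1)-\mu\ell\to0$ in probability.

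Now use isotropy, (7) and a finite net of pairs. For any $\delta'>0$, with probability tending to one,
$$|d_L(x,y)-\mu\ell|\le\delta'\ell\qquad\text{for all }x,y\in Q_R\text{ with }|x-y|=\ell.$$
Cutting a path each time it has moved by $\ell$ gives $d_L(x,y;Q_R)\ge(\mu-\delta')(|x-y|-\ell)$.

If $\delta'<\mu/3$, the same cutting shows that a geodesic between two points of $Q_2$ at distance $\ell$ stays within $2\ell$ of its starting point. Concatenate such geodesics along a straight segment. For $x,y$ at distance at least $2\ell$ from $\partial Q_2$, this gives a path in $Q_2$ of length at most $(\mu+\delta')|x-y|$, from $x$ to a point within $\ell$ of $y$.

The remaining displacements, and those needed to move away from $\partial Q_2$, have size $O(\ell)$ and are controlled by (7). Choose $\ell$ and $\delta'$ small, and then $L$ large. ∎

### C.2. Good scales

For $x\in\mathbb R^d$, let $x_k$ be a nearest point of $e^{-k}\mathbb Z^d$.

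**Lemma 20.** *There are $p_0>0$ and $A<\infty$ with the following property. Suppose each site $(z,k)$ is declared good with probability at least $1-p_0$, according to the noise at levels at least $k$ over $Q_{R+1}(z,k)$. Call $(v,k)$ surrounded if:*

- *all sites $(z,k)$ with $|z-v|_\infty=3Re^{-k}$ are good;*
- *$|\nabla X_k|\le Ae^k$ on $Q_{5R}(v,k)$.*

*Then, almost surely, for every bounded set and all large $n$, each point $x$ of the set has at least $3n/4$ levels $k\in[n,2n[$ at which $(x_k,k)$ is surrounded.*

*Proof.* As $x$ ranges over a bounded set, the sequence $(x_k)_{k<2n}$ takes $O(C^n)$ values, with $C$ depending only on $d$. Fix one of them.

The first condition at level $k$ fails with probability at most $Cp_0$. It involves only noise at $|\cdot|_\infty$-distance between $(2R-2)e^{-k}$ and $(4R+2)e^{-k}$ from $x$. These shells are disjoint for distinct levels of the same parity. The probability of $n/8$ failures is therefore at most $2^{n+1}(Cp_0)^{n/16}$.

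Let $G_i=e^{-i}\sup_{Q_{5R}(x_i,i)}|\nabla X_{i,i+1}|$. These variables are independent and have bounded exponential moments, and
$$\sum_{k<2n}e^{-k}\sup_{Q_{5R}(x_k,k)}|\nabla X_k|\le\sum_{k<2n}\sum_{i<k}e^{i-k}G_i\le\sum_{i<2n}G_i.$$
So the second condition fails at $n/8$ levels with probability at most $C^ne^{-An/8}$. Take $p_0$ small and $A$ large, and apply the Borel–Cantelli lemma. ∎

Call $(z,k)$ *sound* if $\widehat D_k(\Lambda^k)$, recentred at $e^kz$, satisfies
$$\omega(i,Q_3)\le He^{-\beta i/2}\ \text{ for all }i\ge0,\qquad\operatorname{dist}(Q_1,\partial Q_2)\ge1/H,$$
and the same holds for the metric attached to $\widetilde D$. By (R2) and (R3), we can fix $H$ so that this fails with probability at most $p_0/4$.

Good sites will always be sound. If $(v,k)$ is surrounded and $V=Q_{3R}(v,k)$, the connected set $\partial V$ is covered by boundedly many cubes $Q_1(z,k)$ of sound sites. Their weights are comparable to $w(v,k)$. Therefore
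$$\operatorname{diam}_D(\partial V)\le Cw(v,k),\qquad D(Q_1(v,k),\partial V)\ge cw(v,k),\tag{8}$$
and likewise for $\widetilde D$ and $\widetilde w$.

### C.3. Bi-Lipschitz equivalence

**Lemma 21.** *There is a deterministic $C$ such that almost surely $C^{-1}D\le\widetilde D\le CD$.*

*Proof.* Let the good sites be the sound ones. Suppose that, for infinitely many $n$, at least half of the levels $k\in[n,2n[$ satisfy $\widetilde\alpha_k\le\theta\alpha_k$. We claim that $\widetilde D\le C\theta D$, with $C$ independent of $\theta$.

Take such an $n$, large, and a $D$-geodesic $P$ from $x$ to $y$, parametrized by length. Put $t_0=0$. Given $t_i$, Lemma 20 provides a surrounded site $(v,k)$ with $P(t_i)\in Q_1(v,k)$ and $\widetilde\alpha_k\le\theta\alpha_k$. Let $V_i=Q_{3R}(v,k)$, and let $t_{i+1}$ be the next time $P$ hits $\partial V_i$. The procedure stops after finitely many steps.

By (8), every cube but the last satisfies
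$$\operatorname{diam}_{\widetilde D}(\partial V_i)\le C\theta\,(t_{i+1}-t_i).$$
Keep only the cubes that are maximal for inclusion. They still cover $P$. Two intersecting cubes, neither of which contains the other, have intersecting boundaries. So the boundaries form a connected chain from within $Ce^{-n}$ of $x$ to within $Ce^{-n}$ of $y$.

Summing the diameters and using the continuity of $\widetilde D$, we get $\widetilde D(x,y)\le C\theta D(x,y)+o(1)$. This proves the claim.

Possibly after exchanging the two metrics, the hypothesis of the claim holds with $\theta=1$, so $\widetilde D\le CD$. It must fail for some small $\theta>0$, since $\widetilde D$ does not vanish. For that $\theta$ and all large $n$, half of the levels satisfy $\alpha_k\le\theta^{-1}\widetilde\alpha_k$. The claim with the roles exchanged gives $D\le C\theta^{-1}\widetilde D$. ∎

### C.4. Flattening the field

A *perturbation* is a random signed measure $\Lambda'$, independent of $\Lambda$ and supported over $Q_3$ at bounded levels, such that the law of $\Lambda+\Lambda'$ is absolutely continuous with respect to that of $\Lambda$. Its field is
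$$g(x)=\int f(e^r(x-z))\,\Lambda'(dz,dr).$$
Apply (4) with $j$ beyond the levels of $\Lambda'$. This gives $D(\Lambda+\Lambda')=e^g\cdot D(\Lambda)$ almost surely, and likewise for $\widetilde D$.

**Lemma 22.** *Given $M,\delta>0$, there is $K_0$ such that, for all $K\ge K_0$ and $\eta\in\,]0,1/2[$, a finite list of perturbations has the following property. For every $h$ with $\|h\|_{C^1(Q_R)}\le M$, one of them satisfies almost surely*
$$\begin{gathered}g\le0,\qquad g=0\ \text{ outside }Q_{2+\eta},\\ |h+g+K|\le\delta\ \text{ on }Q_2,\qquad h+g\ge-K-\delta\ \text{ on }Q_R.\end{gathered}\tag{9}$$

*Proof.* The set of such $h$ is totally bounded for the uniform norm. It is therefore enough to treat one $h$, with $\delta/2$ in place of $\delta$. We take $K\ge M$.

Suppose $\sigma>0$. Let $\Lambda'$ have density
$$-\frac{K+h(z)}{\int f}\,\mathbf 1_{Q_{2+\eta/2}}(z)\,\mathbf 1_{[r_0,r_0+1]}(r)$$
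with respect to the control measure. This is a Cameron–Martin shift of the Gaussian part. Its field is a mollification of $-(K+h)\mathbf 1_{Q_{2+\eta/2}}$, and (9) holds for large $r_0$.

Otherwise, fix $u<0$ in the support of $\nu$, and define $\lambda>0$ by $K=|u|\lambda^{-d}\int f$. On $Q_3$, let
$$\Phi(x)=\Big(x_1+K^{-1}\int_0^{x_1}h(s,x_2,\dots,x_d)\,ds,\ x_2,\dots,x_d\Big).$$
For large $K$, this is a $C^1$ diffeomorphism onto its image. Its derivative is within $1/2$ of the identity, and its Jacobian is $1+h/K$.

Let $\mathcal P=\Phi^{-1}(\lambda e^{-r}\mathbb Z^d)$. As $r\to\infty$, uniformly for $x\in Q_{5/2}$,
$$\begin{aligned}u\sum_{z\in\mathcal P}f(e^r(x-z))&=u\sum_{n\in\mathbb Z^d}f\big(\Phi'(x)^{-1}(e^r\Phi(x)-\lambda n)\big)+o(1)\\&=-(K+h(x))+O(\lambda)+o(1).\end{aligned}$$
The second equality is the Poisson summation formula for the smooth function $f$. Choose $K$ large so that $O(\lambda)$ is small, and then $r$ large.

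Keep only the points of $\mathcal P\cap Q_{2+\eta/2}$. This does not change the sum on $Q_2$ and can only increase it elsewhere, so (9) holds with room to spare.

For each remaining $z$, add an independent point to the Poisson process of jumps of $\Lambda$. Draw it from the intensity measure, restricted to a small neighbourhood of $(z,r,u)$ and normalized. Adding finitely many such points gives an absolutely continuous law. If the neighbourhoods are small, (9) is preserved. ∎

### C.5. End of the proof

Let $0<c_*\le C_*<\infty$ be the best deterministic constants such that $c_*D\le\widetilde D\le C_*D$ almost surely. Suppose $c_*<C_*$, and put
$$\vartheta=\min\{2,(C_*/c_*)^{1/4}\}>1.$$

**Step 1: choice of the constants.** Near a site $(z,k)$, we use coordinates in which $Q_r(z,k)$ becomes $Q_r$. We measure $D$ in units of $w(z,k)$ and $\widetilde D$ in units of $\widetilde w(z,k)$.

Call the site *calm* if $|\nabla X_k|\le Ae^k$ on $Q_R(z,k)$ in the original coordinates. There are constants $m,H'>0$ such that, at a sound and calm site, both metrics satisfy
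$$D(Q_1,\partial Q_2)\ge m,\qquad D(u,v;Q_3)\le H'|u-v|^{\beta/2}.\tag{10}$$
Choose the following in order. All choices are uniform in the site and symmetric in the two metrics.

1. Choose $\rho\in\,]0,1[$ with $H'\rho^{\beta/2}<m$.
2. Choose $\delta>0$ such that, for all $\mu\in I$ and $r\ge\rho$,
$$e^\delta(\mu r+\delta)+\delta\le\vartheta^{1/2}\mu r,\qquad e^{-\delta}(\mu r-\delta)\ge\vartheta^{-1/2}\mu r.$$
Here $I$ is an interval that serves both metrics in Lemma 19.
3. Choose $J$ such that Lemma 19 applies with this $\delta$, with $p=p_0/8$ and with $L=e^J$. Let $\mu_k,\widetilde\mu_k$ be its constants for the two metrics of index $k+J$.
4. Choose $M_0$ such that $\|X_{k,k+J}\|_{C^1(Q_R)}\le M_0$ except with probability $p_0/4$. On this event, at a calm site, $h=X_{k+J}-X_k(z)$ has $C^1$ norm at most some constant $M$.
5. Choose $K\ge K_0(M,\delta)$ so large that $\tau_k=e^{J-K}\alpha_{k+J}/\alpha_k$ satisfies $e^\delta\tau_k(4\sqrt d\,\mu_k+\delta)\le m$, and likewise with tildes.
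6. Choose $\eta\in\,]0,1/2[$ with $2H'(\sqrt d\,\eta)^{\beta/2}\le\delta\min(\tau_k,\widetilde\tau_k)$.
7. Let $\Lambda'_1,\dots,\Lambda'_{n_0}$ be the list of Lemma 22, moved to the site by translation and scaling. Let $\pi_i$ be the density of the law of $\Lambda+\Lambda_i'$. Choose $N$ such that, except with probability $p_0/4$,
$$\mathbb P\big(\pi_i(\Lambda+\Lambda'_i)\le N\,\big|\,\Lambda\big)\ge\tfrac12\quad\text{for all }i.$$

Declare a site *good* if it is sound and the events in items 3, 4 and 7 hold there, the one in item 3 for both metrics. These events are local, so Lemma 20 applies.

Consider the deterministic numbers
$$\theta_k=\frac{\widetilde\alpha_{k+J}\,\widetilde\mu_k}{\alpha_{k+J}\,\mu_k}.$$
Call $k$ *favourable* if $\theta_k\le\sqrt{c_*C_*}$. This implies $\theta_k\le C_*/\vartheta^2$.

Exchanging the two metrics replaces both $\theta_k$ and $\sqrt{c_*C_*}$ by their inverses. So we may assume that, for $n$ in an infinite set $\mathcal N$, at least half of the levels in $[n,2n[$ are favourable.

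**Step 2: flattening creates a shortcut.** Fix $x\ne y$. Let $\mathcal H(z,k)$ be the event that:

- the site is good and calm;
- $x,y\notin Q_R(z,k)$;
- some $D$-geodesic from $x$ to $y$ meets $Q_1(z,k)$.

Suppose that $\mathcal H(z,k)$ holds and that $k$ is favourable. Take a perturbation from the list satisfying (9) for the current function $h$. Write $D'=e^g\cdot D\le D$ and $\widetilde D'=e^g\cdot\widetilde D\le\widetilde D$.

By (4), in our units,
$$D'=e^{h+g+K}\cdot(\tau_kd_L),$$
where $d_L$ is the metric of Lemma 19 at index $k+J$. The same holds with tildes.

The geodesic that meets $Q_1$ has length at least $2m$ between its first and last visits to $Q_2$. By (9), Lemma 19 and item 5, this part can be replaced by a path of $D'$-length at most $m$. Hence
$$D'(x,y)\le D(x,y)-m.$$
Every $D'$-geodesic from $x$ to $y$ must therefore meet $Q_{2+\eta}$. Let $u$ and $v$ be its first and last points in this cube. Lengths before $u$ and after $v$ are unchanged, so
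$$D(x,y)\le D'(x,y)+D(u,v).$$
Thus $D(u,v)\ge m$, and (10) gives $|u-v|>\rho$.

Join $u$ and $v$ to their projections on $Q_2$. By (10) and item 6, this costs at most $\delta\tau_k$ for $D'$ and $\delta\widetilde\tau_k$ for $\widetilde D'$. Projection does not increase distances. So (9), Lemma 19 and item 2 give
$$D'(u,v)\le\vartheta^{1/2}\tau_k\mu_k|u-v|,\qquad\widetilde D'(u,v)\le\vartheta^{1/2}\widetilde\tau_k\widetilde\mu_k|u-v|.$$
On the other hand, any path in $Q_R$ whose endpoints are at distance $r\ge\rho$ has $D'$-length at least $\vartheta^{-1/2}\tau_k\mu_kr$.

Since $R-3>12\sqrt d\ge\vartheta|u-v|$, the geodesic stays in $Q_R$ between $u$ and $v$. Consequently
$$D'(u,v)\ge\vartheta^{-1/2}\tau_k\mu_k|u-v|.$$
In the original units, these bounds give $\widetilde D'(u,v)\le\vartheta\theta_kD'(u,v)\le(C_*/\vartheta)D'(u,v)$. Hence
$$C_*D'(u,v)-\widetilde D'(u,v)\ge\gamma\,w(z,k)$$
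for a constant $\gamma>0$ independent of $x$, $y$ and the site.

Let $\mathcal G(z,k)$ be the event that every $D$-geodesic from $x$ to $y$ has a segment in $Q_R(z,k)$ whose endpoints $u,v$ satisfy
$$C_*D(u,v)-\widetilde D(u,v)\ge\gamma w(z,k).$$
We have shown that, if $\Lambda\in\mathcal H(z,k)$ and $\Lambda_i'$ is suited to $h$, then $\Lambda+\Lambda'_i\in\mathcal G(z,k)$ almost surely.

**Step 3: the expected gain.** Let $Z\ge0$ be bounded and $\mathcal F_l$-measurable, and let $k\ge l$ be favourable. The perturbations change neither $Z$ nor $w=w(z,k)$. For each $i$,
$$\begin{aligned}\mathbb E[Zw\mathbf 1_{\mathcal G}]&\ge N^{-1}\,\mathbb E\big[Zw\,\mathbf 1_{\mathcal G}(\Lambda+\Lambda_i')\,\mathbf 1_{\{\pi_i(\Lambda+\Lambda'_i)\le N\}}\big]\\&\ge(2N)^{-1}\,\mathbb E\big[Zw\,\mathbf 1_{\mathcal H}\,\mathbf 1_{\{\Lambda_i'\text{ is suited to }h\}}\big].\end{aligned}$$
Summing over $i$ gives $\mathbb E[Zw\mathbf 1_{\mathcal G}]\ge(2Nn_0)^{-1}\,\mathbb E[Zw\mathbf 1_{\mathcal H}]$.

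Put $\Theta=C_*D(x,y)-\widetilde D(x,y)\ge0$. The cubes $Q_R(z,k)$ of level $k$ split into boundedly many families of disjoint cubes. For one family, the segments supplied by the events $\mathcal G$ are disjoint parts of a single geodesic.

Apply the triangle inequality for $\widetilde D$ along this geodesic, with $\widetilde D\le C_*D$ between the segments. This gives $\Theta\ge c\sum_zw(z,k)\mathbf 1_{\mathcal G(z,k)}$. Therefore
$$\mathbb E[Z\Theta]\ge c\,\mathbb E\Big[Z\sum_zw(z,k)\mathbf 1_{\mathcal H(z,k)}\Big].\tag{11}$$

**Step 4: conclusion.** Let $P$ be a $D$-geodesic from $x$ to $y$, parametrized by length, and let $n\in\mathcal N$ be large. By Lemma 20, each point of $P$ lies in a cube $Q_1(v,k)$ with $(v,k)$ surrounded, for at least $n/4$ favourable levels $k\in[n,2n[$.

Suppose the point is at distance more than $Ce^{-n}$ from $x$ and $y$. Then $P$ enters and leaves $V=Q_{3R}(v,k)$. By (8), it spends time at most $Cw(v,k)$ in $V$.

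Moreover, $P$ crosses $\partial V$ in a cube $Q_1(z,k)$ for which $\mathcal H(z,k)$ holds and $w(z,k)\ge cw(v,k)$. Each $z$ arises in this way from boundedly many $v$. The time that $P$ spends within $Ce^{-n}$ of $x$ or $y$ tends to $0$. So, almost surely,
$$\liminf_{n\in\mathcal N}\ \frac1n\sum_{\substack{k\in[n,2n[\\ \text{favourable}}}\ \sum_zw(z,k)\mathbf 1_{\mathcal H(z,k)}\ \ge\ cD(x,y).$$
Average (11) over these levels and apply Fatou's lemma. We obtain
$$\mathbb E[Z\Theta]\ge c_1\,\mathbb E[ZD(x,y)],$$
where $c_1>0$ does not depend on $x$, $y$, $l$ or $Z$.

In other words, $\mathbb E[\Theta-c_1D(x,y)\,|\,\mathcal F_l]\ge0$ for every $l$. The variable $\Theta-c_1D(x,y)$ is an integrable function of the noise. By martingale convergence, it is nonnegative almost surely.

Applying this to all rational pairs and using continuity, we get $\widetilde D\le(C_*-c_1)D$ almost surely. This contradicts the definition of $C_*$. Hence $c_*=C_*$. ∎

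## Appendix D: Proofs of Theorems 4, 5 and 6

By (R2), $D_t(0,e_1)/a_t$ is bounded in $L^q$. So every subsequential limit in Proposition 8 satisfies $\mathbb E[D(0,e_1)]=1$. By Proposition 9, all these limits coincide almost surely. Hence $D_t/a_t$ converges in probability to an admissible metric $D$.

Fix $s\ge0$. By (5) and Lemma 18, the ratios $a_{t+s}/a_t$ are bounded above and below, locally uniformly in $s$. Let $\lambda(s)$ be a limit point as $t\to\infty$. Passing to the limit in (2) as in Section B.5 gives
$$D=\lambda(s)^{-1}e^{X_s}\cdot\Big(e^{-s}D(\Lambda^s)(e^s\,\cdot,e^s\,\cdot)\Big).$$
This identity determines $\lambda(s)$, so the ratios converge.

The function $\lambda$ is multiplicative and locally bounded, so $\lambda(s)=e^{\chi_*s}$ for some $\chi_*$. Then $t^{-1}\ln a_t\to\chi_*$, and thus $\chi_*=\chi$. This proves Theorems 4 and 5.

Let $\widetilde D$ be as in Theorem 6. Iterating its star equation gives (4), with $\alpha_j=e^{-(1+\widetilde\chi)j}$ and $\widehat D_j=\widetilde D$ for every $j$. Property (R1) is assumed, and (R3) holds for a single admissible metric.

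The computation (6) gives (R2), with exponent $p$ and $\beta=1+\widetilde\chi-(\psi(p)+d)/p$. So $\widetilde D$ is a cascade metric, and it is a deterministic multiple of $D$ by Proposition 9. Comparing the two star equations gives $\widetilde\chi=\chi$. ∎
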